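\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\O{{\mathcal O}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\om{\omega}
\def\si{{\sigma}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\RE}{Re}
\numberwithin{equation}{section}

\begin{document}

\title[NLS in arbitrary 2D domains]{Global well-posedness for nonlinear Schr\"odinger equation in arbitrary 2D domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

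\begin{abstract}
We study the nonlinear Schr\"odinger equation with Dirichlet condition in an arbitrary open subset of the plane, with an arbitrary nonnegative, locally integrable potential. For every power nonlinearity, we prove local well-posedness and unconditional uniqueness in the energy space. In the defocusing case the solution is global, and its second order norm grows at most exponentially. In a general open set, only powers up to the cubic one had been treated. The proof rests on a time dependent form of the Br\'ezis-Gallou\"et inequality, whose constants do not depend on the domain.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

In \cite{BrGa80}, Br\'ezis and Gallou\"et solved globally, for $\si=1$ and data in $H^2$, the problem
\begin{equation}\label{eq:power}
 i\d_t u+\Delta u=|u|^{2\si}u,\quad x\in\Omega,\qquad u_{\mid\d\Omega}=0,
\end{equation}
in a smooth domain $\Omega\subset\R^2$. Their tool is the inequality
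\begin{equation}\label{eq:BG}
 \|u\|_{L^\infty}^2\le C\ln\left(2+\|u\|_{H^2}\right)\quad\text{if }\|u\|_{H^1}\le1 .
\end{equation}
The $H^2$-norm grows at the rate $\|u\|_{L^\infty}^{2\si}$, so this argument requires $\si\le1$. The same restriction appears in the uniqueness results for finite energy solutions \cite{Vl84,Og90,OgOz91}, which extend to any open set (see \cite[Section~3.6]{Caz} and \cite{Ha18}).

One more power can be gained. For a damped equation, on a compact surface or with harmonic confinement, Carles and Ozawa \cite{CaOz15} estimate $\d_tu$ instead of $\Delta u$, following Kato \cite{Kato87}, and correct the resulting energy. The rate drops to $\|u\|_{L^\infty}^{2\si-1}$, and \eqref{eq:BG} allows $\si\le3/2$. Ozawa and Visciglia \cite{OzVi16} treat \eqref{eq:power} with $\si=3/2$, for data in $H^2\cap H^1_0$, in domains where the $H^2$ theory of the Laplacian is available. Higher powers have been reached through Strichartz estimates, which use the geometry: smooth bounded domains \cite{An08,BSS08}, non-trapping exterior domains \cite{BGText}, polygons \cite{BFHM12}, or the whole plane with a smooth potential \cite{Fu80,YaZh04}.

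In a general open set, \eqref{eq:power} has global weak solutions for all $\si>0$ \cite[Chapter~3]{Caz}. To our knowledge, their uniqueness and the propagation of regularity were open as soon as $\si>1$. We settle both questions, in the following generality:
\begin{itemize}
\item The open set is arbitrary: it may be unbounded, and have cusps, slits, a fractal boundary or infinitely many holes.
\item Any nonnegative, locally integrable potential may be added.
\item All powers are allowed, and so is exponential growth if the data are small.
\end{itemize}
\smallbreak

The Cauchy problem under study is
\begin{equation}\label{eq:main}
 i\d_tu+\Delta u=V(x)u+g(u),\quad x\in\Omega,\qquad u_{\mid\d\Omega}=0,\qquad u_{\mid t=0}=u_0 .
\end{equation}
The next assumption is in force in the whole paper.

\begin{assumption}\label{hyp:main}
The set $\Omega\subset\R^2$ is open and nonempty, and $0\le V\in L^1_{\rm loc}(\Omega)$. The nonlinearity is $g(z)=f(|z|^2)z$, with $f\in C([0,\infty);\R)$. It is of class $C^1$ on $\C\simeq\R^2$, and for some $\kappa,A>0$,
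\begin{equation}\label{eq:growth}
 |Dg(z)|\le Ae^{\kappa|z|^2},\quad\forall z\in\C .
\end{equation}
We call $g$ \emph{subcritical} if, for every $\kappa>0$, \eqref{eq:growth} holds with some $A$.
\end{assumption}

\begin{remark}
The nonlinearities $\pm|z|^{2\si}z$, $\si>0$, and $(e^{|z|^\beta}-1)z$, $0<\beta<2$, are subcritical. For $\beta=2$, \eqref{eq:growth} holds with $\kappa=2$.
\end{remark}

The energy space is
\begin{equation*}
 \Sigma=\left\{\varphi\in H^1_0(\Omega),\quad \|\varphi\|_\Sigma^2:=\int_\Omega\left(|\nabla\varphi|^2+(1+V)|\varphi|^2\right)<\infty\right\}.
\end{equation*}
Let $H=-\Delta+V$ be the self-adjoint operator on $L^2(\Omega)$ with form domain $\Sigma$. It extends to a bounded map $\Sigma\to\Sigma^*$. If $V=0$ and $\Omega$ is smooth and bounded, then $D(H)=H^2\cap H^1_0$. With $F(\rho)=\int_0^\rho f$, the mass and the energy are
\begin{equation*}
 M(u)=\int_\Omega|u|^2,\qquad E(u)=\int_\Omega\left(|\nabla u|^2+V|u|^2+F(|u|^2)\right).
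\end{equation*}

\begin{definition}[Weak solution]
A weak solution to \eqref{eq:main} on an interval $I\ni0$ is a function $u\in C(I;L^2)\cap L^\infty_{\rm loc}(I;\Sigma)$ such that $g(u)\in L^1_{\rm loc}(I;L^2)$, $u(0)=u_0$, and $i\d_tu=Hu+g(u)$ in the sense of $\Sigma^*$-valued distributions.
\end{definition}
The condition on $g(u)$ is automatic when $g$ is subcritical, see \eqref{eq:gL2}. No energy inequality is required.

\begin{theorem}\label{theo:main}
Let $g$ be subcritical, and $u_0\in\Sigma$.\\
(1) The problem \eqref{eq:main} has a unique maximal weak solution $u$, defined on an open interval $I_{\max}$. It belongs to $C(I_{\max};\Sigma)$, its mass and energy are conserved, and $\|u(t)\|_\Sigma\to\infty$ at any finite endpoint of $I_{\max}$. It depends continuously on $u_0\in\Sigma$, in $C(J;\Sigma)$ for every compact interval $J\subset I_{\max}$.\\
(2) If $F\ge0$, then $I_{\max}=\R$.
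\end{theorem}

\begin{corollary}
For every open set $\Omega\subset\R^2$ and every $\si>0$, \eqref{eq:power} is globally well-posed in $H^1_0(\Omega)$, with uniqueness among all weak solutions.
\end{corollary}

\begin{theorem}\label{theo:reg}
In Theorem~\ref{theo:main}, suppose that $u_0\in D(H)$. Then $u\in C(I_{\max};D(H))\cap C^1(I_{\max};L^2)$. If $F\ge0$, there is $C$, depending only on $g$ and $\|u_0\|_\Sigma$, such that
\begin{equation}\label{eq:expgrowth}
 \|\d_tu(t)\|_{L^2}+\|Hu(t)\|_{L^2}\le Ce^{C|t|}\left(1+\|Hu_0\|_{L^2}\right),\quad\forall t\in\R .
\end{equation}
\end{theorem}
For $\si=1$, the argument based on \eqref{eq:BG} yields a double exponential instead of \eqref{eq:expgrowth}.

\begin{theorem}\label{theo:moser}
There is an absolute constant $\kappa_1>0$ such that, if $F\ge0$, $u_0\in\Sigma$ and $\kappa(M(u_0)+E(u_0))\le\kappa_1$, then \eqref{eq:main} has a unique weak solution in $C(\R;\Sigma)$.
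\end{theorem}
For $\Omega=\R^2$, $V=0$ and $g(z)=(e^{4\pi|z|^2}-1)z$, global well-posedness is proved in \cite{CIMM09} for $E(u_0)\le1$. We do not recover this explicit threshold.
\smallbreak

In Theorem~\ref{theo:reg}, as in \cite{CaOz15}, second order estimates come from an estimate on $\d_tu$, which is closed by a logarithmic inequality. Our proofs use only a time integral of $\|u(t)\|_{L^\infty}$. Our main step is to show that, after integration in time, the Laplacian implicit in \eqref{eq:BG} may be replaced by $i\d_t-H$.

\begin{theorem}\label{theo:BG}
There are absolute constants $c_0>0$ and $C_0\ge1$ with the following property. Let $I$ be a compact interval, $|I|\le1$, and $K>0$. Let $u\in C(I;L^2)$ satisfy $\|u\|_{L^\infty(I;\Sigma)}\le K$ and $G:=i\d_tu-Hu\in L^2(I\times\Omega)$. Then
\begin{equation}\label{eq:BGt}
 \int_I\exp\left(c_0\frac{\|u(t)\|_{L^\infty(\Omega)}^2}{K^2}\right)dt\le C_0\left(1+\frac{\|G\|_{L^2(I\times\Omega)}^2}{K^2}\right).
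\end{equation}
\end{theorem}

\begin{remark}
For $u$ independent of time, \eqref{eq:BGt} is \eqref{eq:BG}. For $G=0$, it shows that $e^{-itH}$ maps $\Sigma$ to $L^q_{\rm loc}(\R;L^\infty(\Omega))$ for all $q<\infty$. Let $V=0$, let $\Omega$ be a disjoint union of balls with radii $r_n\to0$, and let $\varphi_n$ be the first eigenfunction of the $n$-th ball. In dimension $d$, $\|\varphi_n\|_{L^\infty}\approx r_n^{1-d/2}\|\varphi_n\|_{H^1}$. Hence $\Sigma$ cannot be replaced by $D(H^{s/2})$ with $s<1$, and there is no such estimate for $d\ge3$.
\end{remark}

The proof of \eqref{eq:BG} shows that a function of bounded energy is large at a point $x$ only if many dyadic frequencies add up at $x$. Now it is expensive for a large function to vanish on a set of non-negligible capacity. Therefore, for all but a few of these frequencies, the boundary and the potential have small capacity in a disc around $x$ which is many wavelengths wide. Such frequencies disperse as in the free case, so they can be present at $x$ only during a small fraction of the time.

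Several classical ideas enter this argument. The link between capacity and Poincar\'e inequalities goes back to Maz'ya \cite{Mazya}, and the fading of obstacles of small capacity was studied in \cite{RaTa75}. Dispersive estimates for small rough potentials are obtained by perturbation in \cite{RoSc04}. Time intervals depending on the frequency are used as in \cite{BGT,KoTz03}, and the fixed point argument in a weak metric is that of \cite{Kato87}.

\section{Local dispersive estimates}
\label{sec:disp}

\subsection{Preliminary technical results}

Functions on $\Omega$ are extended by zero, so $\Sigma\subset H^1(\R^2)$. We write $\jb{x}=(1+|x|^2)^{1/2}$, and $w_B$ for the mean value of $w$ on a disc $B$. The constants implicit in $\lesssim$ are absolute; in particular, they do not depend on $\Omega$ or $V$. If $\varphi\in\Sigma$, then $\min(|\varphi|,1)\in\Sigma$. If $\varphi\in\Sigma\cap L^\infty$, and if $\zeta$ is bounded with $\nabla\zeta\in L^2(\R^2)$, then $\zeta\varphi\in\Sigma$.

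We need two forms of Trudinger's inequality (see \cite[Chapter~7]{GT} and \cite{AdTa00}).

\begin{lemma}\label{lem:trud}
There is $c_1>0$ such that for every disc $B$, every real $w\in H^1(B)$ with $\|\nabla w\|^2_{L^2(B)}\le a$, and every $s>0$,
\begin{equation*}
 \left|\{x\in B,\ |w(x)-w_B|>s\}\right|\lesssim|B|e^{-c_1s^2/a}.
\end{equation*}
Moreover, $\int_{\R^2}|\varphi|^2e^{2|\varphi|^2}\lesssim1$ whenever $\|\varphi\|_{H^1(\R^2)}\le1$.
\end{lemma}

The semigroup $e^{-tH}$ is dominated by the free one: $|e^{-tH}\varphi|\le e^{t\Delta}|\varphi|$ (see \cite{Ou05}). This has two consequences. First, since the kernel of $(1-\Delta)^{-1}$ is in $L^2(\R^2)$,
\begin{equation}\label{eq:resolvent}
 \|(1+H)^{-1}\|_{L^2\to L^\infty}=\|(1+H)^{-1}\|_{L^1\to L^2}\lesssim1,
\end{equation}
and in particular $D(H)\subset L^\infty$. Second, $H$ satisfies the Davies-Gaffney estimate, which is equivalent to finite speed of propagation \cite[Section~3]{CoSi08}: $\mathbf 1_Y\cos(s\sqrt H)\mathbf 1_{Y'}=0$ if $|s|<\operatorname{dist}(Y,Y')$. The next lemma follows by the method of \cite{CGT82}.

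\begin{lemma}\label{lem:kernel}
If $\psi\in C^4([0,\infty))$ is supported in $[0,64]$, the kernel of $\psi(H)$ satisfies
\begin{equation*}
 |\psi(H)(x,y)|\lesssim\|\psi\|_{C^4}\jb{x-y}^{-3}.
\end{equation*}
\end{lemma}
\begin{proof}
By \eqref{eq:resolvent}, $\|\Psi(\sqrt H)\|_{L^1\to L^\infty}\lesssim\sup_\lambda\jb{\lambda}^4|\Psi(\lambda)|$ for any even function $\Psi$. Taking $\Psi(\lambda)=\psi(\lambda^2)$ settles the case $|x-y|\le2$. Let now $\operatorname{dist}(Y,Y')\ge r\ge1$. Define $\Psi_r$ by $\widehat\Psi_r(s)=(1-\chi(s/r))\widehat\Psi(s)$, where $\chi\in C_c^\infty((-1,1))$ is even and equal to $1$ on $[-1/2,1/2]$. Finite speed of propagation gives $\mathbf 1_Y\psi(H)\mathbf 1_{Y'}=\mathbf 1_Y\Psi_r(\sqrt H)\mathbf 1_{Y'}$. For $n\le4$, we have $|\d_s^n\widehat\Psi(s)|\lesssim s^{-4}\|\psi\|_{C^4}$, hence
\begin{equation*}
 \sup_\lambda\jb{\lambda}^4|\Psi_r(\lambda)|\lesssim\sum_{n\le4}\int_{|s|\ge r/2}|\d_s^n\widehat\Psi(s)|ds\lesssim r^{-3}\|\psi\|_{C^4}.\qedhere
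\end{equation*}
\end{proof}

Fix $\theta\in C^\infty([0,\infty);[0,1])$, equal to $1$ on $[0,1]$ and supported in $[0,4]$. Set $S_j=\theta(4^{-j}H)$ for $j\ge0$, and $P_j=S_j-S_{j-1}$ for $j\ge1$, so that $S_{j+1}S_j=S_j$ and $S_{j+1}P_j=P_j$. The dilation $x\mapsto2^jx$ turns $4^{-j}H$ into the operator associated with $2^j\Omega$ and $4^{-j}V(2^{-j}\cdot)$. Since our constants are absolute, Lemma~\ref{lem:kernel} and the spectral theorem yield
\begin{gather}
 |S_j(x,y)|\lesssim4^j\jb{2^j(x-y)}^{-3},\label{eq:Sj}\\
 \sum_{j\ge1}\|P_j\varphi\|_{L^\infty}^2\lesssim\sum_{j\ge1}4^j\|P_j\varphi\|_{L^2}^2\lesssim\|\varphi\|_\Sigma^2 .\label{eq:LP}
\end{gather}

Let $h\in D(H)$, and let $\zeta$ be real and bounded, with $\nabla\zeta\in L^2(\R^2)$. Testing $Hh$ against $\zeta^2h\in\Sigma$, we find Caccioppoli's inequality
\begin{equation}\label{eq:cacc}
 \int\zeta^2\left(|\nabla h|^2+V|h|^2\right)\le2\int\zeta^2|h||Hh|+4\int|h|^2|\nabla\zeta|^2 .
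\end{equation}
Denote by $p_z(x)=(4\pi z)^{-1}e^{-|x|^2/(4z)}$, $\RE z>0$, the free heat kernel.

\begin{lemma}\label{lem:sample}
There is an absolute $\delta\in(0,1)$ such that, if $v\in L^2(\Omega)$ and $v=S_2v$, then
\begin{equation*}
 \|Hv\|_{L^\infty}\lesssim\|v\|_{L^\infty}\lesssim\|p_\delta*v\|_{L^\infty(\R^2)} .
\end{equation*}
\end{lemma}
\begin{proof}
The function $v$ is bounded, and the first inequality is Lemma~\ref{lem:kernel} applied to $HS_2$. Set $[v]=\sup_y\|v\|_{L^1(B(y,1))}$. We have $\|v\|_{L^\infty}\lesssim[v]$ by \eqref{eq:Sj}, and $[\nabla v]\lesssim\|v\|_{L^\infty}$ by \eqref{eq:cacc}. Since $[v-v(\cdot-y)]\le|y|[\nabla v]$, we have $[v-p_\delta*v]\lesssim\sqrt\delta\,[\nabla v]$. Therefore
\begin{equation*}
 \|v\|_{L^\infty}\lesssim\|p_\delta*v\|_{L^\infty}+\sqrt\delta\,\|v\|_{L^\infty},
\end{equation*}
with a constant independent of $\delta$, and we choose $\delta$ small.
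\end{proof}

\subsection{Comparison with the free Laplacian}

We measure the combined effect of the boundary and of the potential in a disc $B$ by the capacity
\begin{equation*}
 \gamma(B)=\inf\left\{\int_B\left(|\nabla w|^2+Vw^2\right),\quad w\in\Sigma,\ 0\le w\le1,\ w_B>\frac34\right\},
\end{equation*}
with $\inf\emptyset=\infty$. It is invariant under the above dilations. For $r,\eps>0$, the set $\{x,\ \gamma(B(x,r))<\eps\}$ is open.

\begin{lemma}\label{lem:defect}
Let $k\ge4$, $R=2^k$ and $0<\eps\le c_1/48$. Suppose that $B=B(x_0,R)$ satisfies $\gamma(B)<\eps/k$. If $h\in D(H)$, $Hh\in L^\infty$ and $Z\in C_c^\infty(B(x_0,R-1))$, then
\begin{equation*}
 \left|\int\left(Hh\,\bar Z+h\,\Delta\bar Z\right)\right|\lesssim\left(\frac\eps k+2^{-k}\right)\left(\|h\|_{L^\infty}+\|Hh\|_{L^\infty}\right)\|Z\|_{W^{1,\infty}} .
\end{equation*}
\end{lemma}
\begin{proof}
Normalize the last two factors to be equal to $1$. Let $w_1$ be a competitor for $\gamma(B)$ with energy less than $\eps/k$. Set $w=\min(2w_1,1)\in\Sigma$ and $\eta=1-w$. At any point where $\eta\ne0$, we have $|w_1-(w_1)_B|>1/4$. By Lemma~\ref{lem:trud}, $\int_B\eta^2\lesssim4^ke^{-3k}\le2^{-k}$, and thus
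\begin{equation*}
 \beta:=\int_B\left(|\nabla\eta|^2+\eta^2+Vw^2\right)\lesssim\frac\eps k+2^{-k}.
\end{equation*}
Let $B'=B(x_0,R-1)$. We apply \eqref{eq:cacc} with $\zeta=\chi\eta$, where $\chi\in C_c^\infty(B;[0,1])$ is equal to $1$ on $B'$ and $|\nabla\chi|\le2$:
\begin{equation}\label{eq:cacc2}
 \int_{B'}\eta^2\left(|\nabla h|^2+V|h|^2\right)\lesssim\beta .
\end{equation}
Since $1-\eta^2=w(w+2\eta)$, the function $(1-\eta^2)Z$ belongs to $\Sigma$. Testing $Hh$ against it, and using $\int h\Delta\bar Z=-\int\nabla h\cdot\nabla\bar Z$, we get
\begin{equation*}
 \int\left(Hh\,\bar Z+h\Delta\bar Z\right)=\int Hh\,\eta^2\bar Z-\int\nabla h\cdot\nabla\left(\eta^2\bar Z\right)+\int Vh\left(w^2+2w\eta\right)\bar Z .
\end{equation*}
The modulus of the right hand side is at most a constant times
\begin{equation*}
 \int_{B'}\left(\eta^2+\eta|\nabla h|\left(|\nabla\eta|+\eta\right)+Vw^2+Vw\,\eta|h|\right).
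\end{equation*}
This is $\lesssim\beta$, by \eqref{eq:cacc2} and the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Dispersion in discs of small capacity}

\begin{proposition}\label{prop:disp}
There are absolute constants $\eps_0\in(0,1)$ and $k_0\ge4$ with the following property. Let $k\ge k_0$ and $\gamma(B(x_0,2^k))<\eps_0/k$. If $\varphi\in L^2(\Omega)$ is supported in $B(x_0,1)$, then
\begin{equation*}
 \|e^{-itH}S_1^2\varphi\|_{L^\infty}\lesssim\jb{t}^{-1}\|\varphi\|_{L^1},\quad|t|\le2^{k/2}.
\end{equation*}
\end{proposition}
\begin{proof}
Let $\eps_0\le c_1/48$; the implicit constants below do not depend on $\eps_0$. Set $R=2^k$, $\|\varphi\|_{L^1}=1$ and $v(t)=e^{-itH}S_1^2\varphi$, so that $v=S_2v$. By \eqref{eq:resolvent} and Lemma~\ref{lem:kernel}, we have $\|v(t)\|_{L^\infty}\lesssim1$ for all $t$, $\|v(0)\|_{L^1}\lesssim1$, and
\begin{equation}\label{eq:far}
 |v(t,x)|\lesssim\jb{t}^4R^{-3}\lesssim R^{-1}\quad\text{if }|x-x_0|\ge R/4,\ |t|\le\sqrt R .
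\end{equation}
Let $\mathcal M=\sup_{|t|\le\sqrt R}\jb{t}\|v(t)\|_{L^\infty}<\infty$. We fix $|t|\le\sqrt R$ and $y\in\R^2$, and estimate $p_\delta*v(t,y)$. If $|y-x_0|\ge R/2$, this quantity is $O(R^{-1})$, by \eqref{eq:far} and the decay of $p_\delta$.

Suppose $|y-x_0|<R/2$. Let $\chi\in C_c^\infty(B(x_0,R-1))$ be equal to $1$ on $B(x_0,3R/4)$, with $\|\chi\|_{C^2}\lesssim1$, and set
\begin{equation*}
 Z(s,x)=\chi(x)\,p_{\delta+i(s-t)}(x-y),\qquad r=(i\d_s+\Delta)Z,
\end{equation*}
for $s$ between $0$ and $t$. The function $p_{\delta+i\tau}$ solves the free Schr\"odinger equation, and
\begin{equation*}
 |p_{\delta+i\tau}(x)|+|\nabla p_{\delta+i\tau}(x)|\lesssim\frac1{\jb{\tau}}\exp\left(-\frac{\delta|x|^2}{8\jb{\tau}^2}\right).
\end{equation*}
Hence $\|Z(s)\|_{W^{1,\infty}}\lesssim\jb{t-s}^{-1}$. The remainder $r$ is supported where $|x-y|\ge R/4$, and $\jb{t-s}^2\le1+R$, so $\|r(s)\|_{L^1}\lesssim R^{-2}$. We compute
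\begin{equation*}
 \frac{d}{ds}\int v\bar Z=-i\int\left(Hv\,\bar Z+v\,\Delta\bar Z\right)+i\int v\bar r .
\end{equation*}
Lemmas~\ref{lem:sample} and \ref{lem:defect} give
\begin{equation*}
 \left|\frac{d}{ds}\int v\bar Z\right|\lesssim\left(\frac{\eps_0}k+2^{-k}\right)\frac{\mathcal M}{\jb{s}\jb{t-s}}+R^{-2}.
\end{equation*}
At $s=0$, we have $|\int v\bar Z|\lesssim\jb{t}^{-1}$. At $s=t$, we have $\int v\bar Z=p_\delta*v(t,y)+O(R^{-1})$. Finally,
\begin{equation*}
 \left|\int_0^t\frac{ds}{\jb{s}\jb{t-s}}\right|\lesssim\frac{\ln(2+|t|)}{\jb{t}}\lesssim\frac{k}{\jb{t}} .
\end{equation*}
For all $y$, we have thus proved that $\jb{t}|p_\delta*v(t,y)|\lesssim1+(\eps_0+k2^{-k})\mathcal M$. By Lemma~\ref{lem:sample},
\begin{equation*}
 \mathcal M\lesssim1+\left(\eps_0+k2^{-k}\right)\mathcal M,
\end{equation*}
and we choose $\eps_0$ small and $k_0$ large.
\end{proof}

From now on, $\eps_0$ and $k_0$ are fixed. For integers $j\ge k\ge k_0$, we introduce the open set
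\begin{equation*}
 \O_{j,k}=\left\{x\in\R^2,\quad\gamma\left(B(x,2^{k-j})\right)<\eps_0/k\right\}.
\end{equation*}

\begin{corollary}\label{cor:stri}
Let $j\ge k\ge k_0$, and let $J$ be an interval with $|J|\le2^{k/2}4^{-j}$. Then
\begin{equation*}
 \int_J\|e^{-itH}P_j\varphi\|_{L^\infty(\O_{j,k})}^2dt\lesssim k\|P_j\varphi\|_{L^2}^2,\quad\forall\varphi\in L^2(\Omega).
\end{equation*}
\end{corollary}
\begin{proof}
The two sides scale in the same way under $(t,x)\mapsto(4^jt,2^jx)$, and $P_j=S_{j+1}P_j$. Let $\O=\{x,\ \gamma(B(x,2^k))<\eps_0/k\}$ and $|J|\le2^{k/2}$. It suffices to show that $e^{-itH}S_1$ maps $L^2$ to $L^2(J;L^\infty(\O))$ with norm $\lesssim\sqrt k$.

A function vanishing outside $\O$ is a sum of functions with disjoint supports, each contained in a unit disc centered in $\O$. The estimate of Proposition~\ref{prop:disp} therefore holds for it. If $\Phi(t)$ vanishes outside $\O$ for all $t$, then
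\begin{equation*}
 \left\|\int_Je^{itH}S_1\Phi(t)dt\right\|_{L^2}^2\lesssim\iint_{J\times J}\frac{\|\Phi(t)\|_{L^1}\|\Phi(s)\|_{L^1}}{\jb{t-s}}\,ds\,dt\lesssim k\|\Phi\|_{L^2(J;L^1)}^2 ,
\end{equation*}
by Young's inequality. We conclude by duality.
\end{proof}

\section{Time dependent Br\'ezis-Gallou\"et inequality}
\label{sec:BG}

\subsection{Counting the scales of large capacity}

For a given point $x\in\R^2$ and $\varphi\in\Sigma$, we write
\begin{equation*}
 B_n=B(x,2^{-n}),\qquad\mu_n=|\varphi|_{B_n},\qquad n\in\Z .
\end{equation*}
If $\|\varphi\|_\Sigma\le1$, Poincar\'e's inequality, which is scale invariant in 2D, gives
\begin{equation}\label{eq:poinc}
 \frac1{|B_n|}\int_{B_n}\big||\varphi|-\mu_n\big|\lesssim1,\qquad\text{hence}\qquad|\mu_{n+1}-\mu_n|\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:count}
There is an absolute $\lambda_0\ge1$ such that for $\|\varphi\|_\Sigma\le1$, $x\in\R^2$, $\lambda\ge\lambda_0$ and $k\ge1$,
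\begin{equation*}
 \#\left\{n\in\Z,\quad\mu_n>\lambda\ \text{ and }\ \gamma(B_n)\ge\eps_0/k\right\}\lesssim k^2/\lambda^2 .
\end{equation*}
\end{lemma}
\begin{proof}
Let $L=\lceil40k/\eps_0\rceil$, and suppose $\mu_n>\lambda$. Set
\begin{equation*}
 w_0=\min\left(\frac{|\varphi|}\lambda,1\right),\qquad\zeta(y)=\min\left(1,\left(1+\frac{\log_2(2^n|y-x|)}{L}\right)_+\right).
\end{equation*}
The function $\zeta$ vanishes on $B_{n+L}$, and a direct computation gives $\int|\nabla\zeta|^2\le10/L$ and $(1-\zeta)_{B_n}\le1/L\le1/8$. Since $1-w_0\le\big||\varphi|-\mu_n\big|/\lambda$, \eqref{eq:poinc} gives $(1-w_0)_{B_n}<1/8$ if $\lambda_0$ is large. Thus $w_0\zeta$ is a competitor for $\gamma(B_n)$, and
\begin{equation*}
 \gamma(B_n)\le\frac{2e_n}{\lambda^2}+\frac{20}{L},\quad\text{where}\quad e_n=\int_{B_n\setminus B_{n+L}}\left(|\nabla\varphi|^2+V|\varphi|^2\right).
\end{equation*}
If $\gamma(B_n)\ge\eps_0/k$, this forces $e_n\ge\eps_0\lambda^2/(4k)$. As $\sum_ne_n\le L$, the number of such $n$ is at most $4kL/(\eps_0\lambda^2)$.
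\end{proof}

\subsection{A refined inequality at fixed time}

For $k\ge k_0$, set
\begin{equation*}
 N_k(\varphi)=\Big(\sum_{j\ge k}\|P_j\varphi\|_{L^\infty(\O_{j,k})}^2\Big)^{1/2}.
\end{equation*}

\begin{proposition}\label{prop:refined}
There are absolute constants $m_0\ge k_0$ and $C_1$ such that for every integer $m\ge m_0$ and every $\varphi\in\Sigma$,
\begin{equation*}
 \|\varphi\|_{L^\infty}\le C_1\sqrt m\Big(\|\varphi\|_\Sigma+\sum_{\ell\ge0}2^\ell N_{2^\ell m}(\varphi)\Big).
\end{equation*}
\end{proposition}
Note that $N_k(\varphi)\lesssim2^{-k}\|H\varphi\|_{L^2}$, so a suitable choice of $m$ gives back \eqref{eq:BG}.

\begin{proof}
By homogeneity, let $\|\varphi\|_\Sigma=1$. Set $\lambda=\sqrt m$, with $m_0\ge\lambda_0^2$. We discard a null set of points $x$, so that:
\begin{itemize}
\item $\mu_n\to|\varphi(x)|$ as $n\to\infty$,
\item $S_j\varphi(x)\to\varphi(x)$ as $j\to\infty$ (recall that $\sum\|P_j\varphi\|_{L^2}<\infty$),
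\item the countably many almost everywhere bounds used below hold at $x$.
\end{itemize}
We have $\mu_0\le1\le\lambda$. If $\mu_n\le\lambda$ for infinitely many $n\ge0$, then $|\varphi(x)|\le\lambda$, and we are done. Otherwise, let $n\ge0$ be the last index such that $\mu_n\le\lambda$. By \eqref{eq:Sj} and \eqref{eq:poinc},
\begin{equation*}
 |S_n\varphi(x)|\lesssim\sum_{r\ge0}2^{-r}\mu_{n-r}\lesssim\mu_n+1\lesssim\sqrt m .
\end{equation*}

It remains to estimate $\sum_{j>n}|P_j\varphi(x)|$. For $\ell\ge0$ and $k=2^\ell m$, let
\begin{equation*}
 \mathcal E_\ell=\left\{j>n,\quad j\le n+k\ \text{ or }\ x\notin\O_{j,k}\right\}.
\end{equation*}
If $j\in\mathcal E_\ell$ and $j>n+k$, then $\gamma(B_{j-k})\ge\eps_0/k$, and $\mu_{j-k}>\lambda$ by the choice of $n$. Lemma~\ref{lem:count} yields
\begin{equation*}
 \#\mathcal E_\ell\lesssim k+k^2/m\lesssim4^\ell m .
\end{equation*}
Each $j>n$ belongs to $\mathcal E_\ell$ for $\ell$ large. So either $j\in\mathcal E_0$, or $j\in\mathcal E_{\ell+1}\setminus\mathcal E_\ell$ for some $\ell$. In the latter case, $j>2^\ell m$ and $x\in\O_{j,2^\ell m}$. The Cauchy-Schwarz inequality on each of these sets, and \eqref{eq:LP}, give
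\begin{align*}
 \sum_{j>n}|P_j\varphi(x)|&\lesssim(\#\mathcal E_0)^{1/2}+\sum_{\ell\ge0}(\#\mathcal E_{\ell+1})^{1/2}N_{2^\ell m}(\varphi)\\
 &\lesssim\sqrt m\Big(1+\sum_{\ell\ge0}2^\ell N_{2^\ell m}(\varphi)\Big).\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{theo:BG}}

We first show that $N_k(u(t))$ is small on average. Let $j\ge k\ge k_0$ and $\tau=2^{k/2}4^{-j}$. Cut $I$ into $\lceil|I|/\tau\rceil$ intervals $J$ of equal length, so that $|J|\le\tau$ and $|J|^{-1}\le\tau^{-1}+|I|^{-1}$. For $t,t_0\in J$,
\begin{equation*}
 P_ju(t)=e^{-i(t-t_0)H}P_ju(t_0)-i\int_{t_0}^te^{-i(t-s)H}P_jG(s)ds .
\end{equation*}
Corollary~\ref{cor:stri} and Minkowski's inequality give
\begin{equation*}
 \int_J\|P_ju(t)\|_{L^\infty(\O_{j,k})}^2dt\lesssim k\left(\|P_ju(t_0)\|_{L^2}^2+\tau\|P_jG\|_{L^2(J\times\Omega)}^2\right).
\end{equation*}
We average over $t_0\in J$, then sum over $J$. Since $\tau\le2^{-k/2}$ and $\tau^{-1}+|I|^{-1}\le2|I|^{-1}2^{-k/2}4^j$, we obtain
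\begin{equation*}
 \int_I\|P_ju(t)\|_{L^\infty(\O_{j,k})}^2dt\lesssim k2^{-k/2}\left(\frac{4^j}{|I|}\|P_ju\|_{L^2(I\times\Omega)}^2+\|P_jG\|_{L^2(I\times\Omega)}^2\right).
\end{equation*}
Set $Q=K^2+\|G\|_{L^2(I\times\Omega)}^2$. Summing over $j\ge k$ and using \eqref{eq:LP},
\begin{equation*}
 \int_IN_k(u(t))^2dt\lesssim k2^{-k/2}Q .
\end{equation*}
Consequently, the function $\rho_m(t)=\sum_{\ell\ge0}2^\ell N_{2^\ell m}(u(t))$ satisfies
\begin{equation*}
 \|\rho_m\|_{L^2(I)}\lesssim\sqrt Q\sum_{\ell\ge0}2^\ell(2^\ell m)^{1/2}2^{-2^\ell m/4}\lesssim2^{-m/8}\sqrt Q .
\end{equation*}
By Proposition~\ref{prop:refined} and Chebyshev's inequality, for all $m\ge m_0$,
\begin{equation*}
 \left|\left\{t\in I,\ \|u(t)\|_{L^\infty}>2C_1K\sqrt m\right\}\right|\le\left|\{\rho_m>K\}\right|\lesssim2^{-m/4}\frac Q{K^2}.
\end{equation*}
In particular, $u(t)\in L^\infty$ for almost every $t$. The left hand side of \eqref{eq:BGt} is then at most
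\begin{equation*}
 e^{4c_0C_1^2m_0}+C\frac Q{K^2}\sum_{m\ge m_0}e^{4c_0C_1^2(m+1)}2^{-m/4},
\end{equation*}
and the series converges for $c_0=(\ln2)/(32C_1^2)$. This proves Theorem~\ref{theo:BG}.

\section{Local Cauchy problem in the energy space}
\label{sec:local}

Let $\kappa_0=\min(c_0/2,1)$. In this section and in Sections~\ref{sec:dt} and \ref{sec:cons}, we fix $K>0$ such that
\begin{equation}\label{eq:small}
 \kappa K^2\le\kappa_0 .
\end{equation}
When $g$ is subcritical, any $K$ is allowed, since $\kappa$ may be chosen accordingly. As $|g(z)|\le A|z|e^{\kappa|z|^2}$, Lemma~\ref{lem:trud} gives
\begin{equation}\label{eq:gL2}
 \|g(\varphi)\|_{L^2}\lesssim AK\quad\text{if }\|\varphi\|_\Sigma\le K .
\end{equation}
Set $\om_u(t)=\exp(\kappa\|u(t)\|_{L^\infty}^2)$. From \eqref{eq:growth} and the chain rule,
\begin{equation}\label{eq:gest}
 \|g(u)\|_\Sigma\le A\om_u\|u\|_\Sigma,\qquad|g(u)-g(v)|\le A(\om_u+\om_v)|u-v| .
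\end{equation}
By \eqref{eq:small}, $\om_u^2$ is bounded by the integrand in \eqref{eq:BGt}. Finally, weak solutions satisfy Duhamel's formula $u=\mathcal T(u)$, where
\begin{equation*}
 \mathcal T(u)(t)=e^{-itH}u_0-i\int_0^te^{-i(t-s)H}g(u(s))ds .
\end{equation*}

\subsection{Uniqueness}
\label{sec:unique}

Let $u$ be any weak solution on $I$ such that $\|u\|_{L^\infty(I;\Sigma)}\le K$. By \eqref{eq:gL2}, Theorem~\ref{theo:BG} applies with $G=g(u)$ on every compact interval $J\subset I$ with $|J|\le1$:
\begin{equation}\label{eq:apriori}
 \int_J\om_u(t)^2dt\lesssim1+A^2 .
\end{equation}
If $v$ is another such solution, Duhamel's formula, \eqref{eq:gest} and Gronwall's lemma yield
\begin{equation}\label{eq:diff}
 \|u(t)-v(t)\|_{L^2}\le\|u(0)-v(0)\|_{L^2}\exp\left(A\left|\int_0^t(\om_u+\om_v)\right|\right).
\end{equation}
The integral is finite by \eqref{eq:apriori}, so $u=v$ if $u(0)=v(0)$.

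\subsection{Existence}
\label{sec:exist}

Let $\|u_0\|_\Sigma\le K/2$ and $I=[-T,T]$, with $T\le1/2$. The set
\begin{equation*}
 X=\left\{u\in C(I;L^2),\quad\|u\|_{L^\infty(I;\Sigma)}\le K,\quad\int_I\om_u^2\le2C_0\right\}
\end{equation*}
contains $0$. It is closed in $C(I;L^2)$, by lower semicontinuity of the norms and Fatou's lemma. For $u\in X$, we have $\int_I\om_u\le2\sqrt{C_0T}$. In view of \eqref{eq:gL2}, we can choose $T$, depending only on $A$, such that
\begin{equation}\label{eq:T}
 A\int_I\om_u\le\frac14,\qquad\|g(u)\|_{L^2(I\times\Omega)}\le K,\qquad\forall u\in X .
\end{equation}
Let $u\in X$. By \eqref{eq:gest}, $\|g(u)\|_{L^1(I;\Sigma)}\le K/4$. Since $e^{-itH}$ is unitary on $\Sigma$, $\mathcal T(u)$ belongs to $C(I;\Sigma)$, with norm at most $K$. Theorem~\ref{theo:BG}, applied to $\mathcal T(u)$ with $G=g(u)$, then shows that $\mathcal T(u)\in X$. By \eqref{eq:gest} and \eqref{eq:T}, $\mathcal T$ is a contraction for the norm of $C(I;L^2)$. Its fixed point is a weak solution, and belongs to $C(I;\Sigma)$.

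\subsection{Continuity with respect to the data}
\label{sec:cont}

Let $u_{0,n}\to u_0$ in $\Sigma$, with all norms at most $K/2$, and let $u_n,u\in X$ be the corresponding solutions. By \eqref{eq:diff}, $u_n\to u$ in $C(I;L^2)$. Set
\begin{equation*}
 \varpi_n=\om_{u_n}+\om_u,\qquad r_n=\left\|\left(Dg(u_n)-Dg(u)\right)\nabla u\right\|_{L^2}.
\end{equation*}
Then $\|g(u_n)-g(u)\|_\Sigma\le A\varpi_n\|u_n-u\|_\Sigma+r_n$, and \eqref{eq:T} gives
\begin{equation*}
 \|u_n-u\|_{L^\infty(I;\Sigma)}\le2\|u_{0,n}-u_0\|_\Sigma+2\int_Ir_n .
\end{equation*}
Let $N>0$. Since $r_n\le AK\varpi_n$, the times where $\varpi_n>N$ contribute at most $8AKC_0/N$ to the last integral. At the other times, $|Dg(u_n)-Dg(u)|\le AN$, so their contribution goes to zero by dominated convergence (every subsequence of $u_n$ has a subsequence converging almost everywhere). Hence $u_n\to u$ in $C(I;\Sigma)$.

\section{Second order estimates and global existence}
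\label{sec:global}

\subsection{Estimate of the time derivative}
\label{sec:dt}

As in \cite{Kato87,CaOz15}, we bound $\d_tu$ first, and read the bound on $Hu$ from the equation. No derivative in $x$ is taken, so the boundary plays no role.

\begin{proposition}\label{prop:dt}
Let $u$ be a weak solution on $I$, with $\|u\|_{L^\infty(I;\Sigma)}\le K$ and $u_0\in D(H)$. Then $u\in C(I;D(H))\cap C^1(I;L^2)$, and for some $C$ depending only on $A$,
\begin{equation*}
 \|\d_tu(t)\|_{L^2}+\|Hu(t)\|_{L^2}\le Ce^{C|t|}\left(K+\|Hu_0\|_{L^2}\right),\quad\forall t\in I .
\end{equation*}
\end{proposition}
\begin{proof}
We treat $t\ge0$, negative times being similar. Duhamel's formula and \eqref{eq:gL2} give, for $h>0$,
\begin{equation*}
 \|u(h)-u_0\|_{L^2}\lesssim h\left(\|Hu_0\|_{L^2}+AK\right).
\end{equation*}
By \eqref{eq:apriori}, $\int_0^t\om_u\lesssim(1+A)(1+t)$. We apply \eqref{eq:diff} with $v=u(\cdot+h)$ and $h\le1$:
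\begin{equation*}
 \|u(t+h)-u(t)\|_{L^2}\le Ch\,e^{Ct}\left(K+\|Hu_0\|_{L^2}\right).
\end{equation*}
Thus $u\in W^{1,\infty}_{\rm loc}(I;L^2)$, with the required bound on $\d_tu$. The bound on $Hu=i\d_tu-g(u)$ follows from \eqref{eq:gL2}. By \eqref{eq:resolvent}, $u$ is bounded locally in time, so $g(u)\in W^{1,\infty}_{\rm loc}(I;L^2)$. A solution of $i\d_tu=Hu+G$ with $u_0\in D(H)$ and $G\in W^{1,1}_{\rm loc}(I;L^2)$ belongs to $C(I;D(H))\cap C^1(I;L^2)$ (see \cite[Section~4.1]{CaHa}), which ends the proof.
\end{proof}

\subsection{Conservation laws}
\label{sec:cons}

Let $u$ be the solution built in Section~\ref{sec:exist}. If $u_0\in D(H)$, Proposition~\ref{prop:dt} justifies the computations
\begin{equation*}
 \frac d{dt}M(u)=2\RE\int_\Omega\bar u\,\d_tu=0,\qquad\frac d{dt}E(u)=2\RE\int_\Omega\left(Hu+g(u)\right)\d_t\bar u=0 .
\end{equation*}
By \eqref{eq:gL2}, the map $\varphi\mapsto\int F(|\varphi|^2)$ is Lipschitz for the $L^2$-norm on the ball $\{\|\varphi\|_\Sigma\le K\}$. Hence $E$ is continuous on this ball. For a general $u_0$, we approximate by $S_ju_0\in D(H)$, which satisfies $\|S_ju_0\|_\Sigma\le\|u_0\|_\Sigma$. Section~\ref{sec:cont} shows that mass and energy are conserved in this case too.

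\subsection{Proof of Theorems~\ref{theo:main}, \ref{theo:reg} and \ref{theo:moser}}

Let $g$ be subcritical. For any $K>0$, we take $\kappa=\kappa_0/K^2$ and the corresponding $A$. Two weak solutions are bounded in $\Sigma$ on compact intervals, so Section~\ref{sec:unique} gives uniqueness. By Section~\ref{sec:exist}, the existence time is bounded from below on bounded subsets of $\Sigma$. This yields the maximal solution and the blow-up alternative. The conservation laws and the continuous dependence extend to compact subintervals of $I_{\max}$ in finitely many steps.

If $F\ge0$, then
\begin{equation}\label{eq:bound}
 \|u(t)\|_\Sigma^2\le M(u_0)+E(u_0),\quad\forall t\in I_{\max},
\end{equation}
hence $I_{\max}=\R$, and Theorem~\ref{theo:main} is proved. By \eqref{eq:gL2}, the right hand side of \eqref{eq:bound} is bounded in terms of $g$ and $\|u_0\|_\Sigma$. Theorem~\ref{theo:reg} then follows from Proposition~\ref{prop:dt}.

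For Theorem~\ref{theo:moser}, set $K^2=\kappa_0/\kappa$ and $\kappa_1=\kappa_0/4$. By \eqref{eq:bound}, the local solution satisfies $\|u(t)\|_\Sigma\le K/2$. The construction of Section~\ref{sec:exist} can thus be iterated with a fixed time step, and gives a solution $u\in C(\R;\Sigma)$. Let $v\in C(\R;\Sigma)$ be another weak solution. If $v(t_0)=u(t_0)$, then $\|v(t)\|_\Sigma\le K$ near $t_0$, so $v=u$ near $t_0$ by Section~\ref{sec:unique}. The set $\{t,\ v(t)=u(t)\}$ is therefore open, closed and nonempty, and $v=u$.

\end{document}
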